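# Principal ample groupoid models for UCT Kirchberg algebras in every possible dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every UCT Kirchberg algebra $A$ is the C\*-algebra of a principal ample groupoid, and we determine the possible dynamic asymptotic dimensions of such groupoids. Every value $2\le d\le\infty$ occurs, and $d=1$ occurs if and only if $K_1(A)$ is torsion-free. Each possible value is attained by continuum many pairwise non-isomorphic groupoids. In particular, for $2\le k\le\infty$ and $1\le d\le\infty$, the Cuntz algebra $\mathcal O_k$ has continuum many non-conjugate C\*-diagonals with Cantor spectrum and diagonal dimension $d$.

## 1. Introduction

Groupoids are second countable, locally compact, Hausdorff and étale. A groupoid is *ample* if its unit space is totally disconnected. A *model* for a C\*-algebra $A$ is a groupoid $G$ with $C_r^*(G)\cong A$. A principal model gives a C\*-diagonal $C_0(G^{(0)})\subseteq A$, and non-isomorphic principal models give non-conjugate diagonals [Ku, Re].

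We recall the dynamic asymptotic dimension from [GWY]. One has $\operatorname{dad}(G)\le d$ if, for every open relatively compact $K\subseteq G$, there are open sets $U_0,\dots,U_d$ covering $\mathsf s(K)\cup\mathsf r(K)$ such that each set $\{\gamma\in K:\mathsf s(\gamma),\mathsf r(\gamma)\in U_i\}$ generates a relatively compact subgroupoid.

### Previous results

Brown, Clark, Sierakowski and Sims [BCSS] found principal ample models for UCT Kirchberg algebras with the K-theory of a simple AF algebra or of certain A$\mathbb T$ algebras. Sibbel and Winter [SW] found one for $\mathcal O_2$, and Evington and Sibbel [ES1] for $\mathcal O_k$ with $k<\infty$. For finite $k$, Evington and Sibbel [ES2] then proved:

- $\mathcal O_k$ has a principal ample model of dimension one;
- for even $k$, it has such a model of each dimension $1\le d\le\infty$;
- for odd $k$, it has at least two non-isomorphic principal ample models.

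More recently, Evington and Sibbel constructed principal models for $\mathcal O_\infty$ and the stable UCT Kirchberg algebras [ES3], and then for all UCT Kirchberg algebras [ES4]. The last result was obtained independently by Oyetunbi and Yang [OY]; see also [DPS]. These general constructions use minimal dynamics on an infinite connected space. They give finite-dimensional unit spaces, rather than totally disconnected ones.

### New results

**Theorem A.** *Let $A$ be a UCT Kirchberg algebra, unital or not, and let $d\in\{0,1,2,\dots,\infty\}$. The following are equivalent.*

(a) *Either $d\ge2$, or $d=1$ and $K_1(A)$ is torsion-free.*

(b) *$A\cong C_r^*(G,\Sigma)$ for a twist $\Sigma$ over a principal ample groupoid $G$ with $\operatorname{dad}(G)=d$.*

(c) *There are $2^{\aleph_0}$ principal ample groupoids $G$ with $C_r^*(G)\cong A$ and $\operatorname{dad}(G)=d$, no two of which have isomorphic restrictions to non-empty compact open sets of units.*

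*When $A$ is unital, the unit spaces in* (c) *are Cantor spaces.*

**Corollary B.** *Let $A$ be a unital UCT Kirchberg algebra and let $d$ satisfy* (a). *Then $A$ has $2^{\aleph_0}$ pairwise non-conjugate C\*-diagonals with Cantor spectrum and diagonal dimension exactly $d$. This applies to $\mathcal O_k$ for all $2\le k\le\infty$ and $1\le d\le\infty$.*

Theorem A lowers the dimension of the unit space in [ES4, OY] to zero. To my knowledge, even the existence of one Cantor spectrum diagonal in $\mathcal O_\infty$ is new. The theorem also settles the odd case left open in [ES2], extends the results of that paper to all UCT Kirchberg algebras, and gives continuum many models in each dimension. Both the range of dimensions and the cardinality are optimal.

### Method and credits

We write $A$, up to stable isomorphism, as an inductive limit of sums of $d$-fold tensor products of graph algebras. The groupoids of these algebras have isotropy, which is detected by their $\mathbb Z^d$-valued degree cocycles. The $n$-th connecting map makes the cocycle a coboundary modulo a large prime $N_n$, while inducing a prescribed map on K-theory. This removes the isotropy in the limit and bounds the dimension. The primes $N_n$ can be recovered, up to a finite set, from the odometers contained in the limit groupoid.

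Inductive limit models for Kirchberg algebras are classical [Rø, §8.4], and inductive limits of Cartan pairs are central to [Li]. Our towers are a finite version of the device used to remove isotropy in [SW, ES1]. The dichotomy in (a) is the one Jaime and Willett [JW] found for complexity rank, and we deduce (b)⇒(a) from their work; see [BDGW] for a related homological obstruction. The main new implication is (a)⇒(c).

We use the Kirchberg–Phillips theorem [Ph; Rø, Theorem 8.4.1]. It says that stable UCT Kirchberg algebras are classified by $(K_0,K_1)$, and unital ones by $(K_0,[1],K_1)$. We also use Zhang's theorem that a non-unital Kirchberg algebra is stable [Rø, §4.1].

## 2. Building blocks

### Bisections

For an ample groupoid $H$, let $S(H)$ be the countable set of compact open bisections. Let $P(H)\subseteq S(H)$ consist of the compact open sets of units. We identify these sets with their indicator functions in $C_r^*(H)$. Each $g\in S(H)$ is a partial isometry and acts as a homeomorphism $x\mapsto gx$ from $g^*g$ onto $gg^*$. For a cocycle $c$ on $H$, we write $c(g,x)$ for its value on the arrow of $g$ with source $x$.

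A \*-homomorphism $\psi:C_r^*(H)\to C_r^*(H')$ is *spatial* if $\psi(S(H))\subseteq S(H')$. Suppose that $H^{(0)}$ is compact and that $c:H\to\mathbb Z^m$ is a continuous cocycle. An *$N$-tower* for $\psi$ is a family of orthogonal projections $q_j\in P(H')$, $j\in(\mathbb Z/N)^m$, with sum $\psi(1)$, such that
$$\psi(g)q_j=q_{j+k}\psi(g)\qquad\text{whenever } g\in S(H)\text{ and } c\equiv k\text{ on }g.$$

### Graphs

A *block* is one of the following directed graphs.

- $R_k$, for $2\le k\le\infty$, has one vertex and $k$ loops, numbered $1,2,\dots$.
- $Q$ has two vertices $+$ and $-$, loops $e_1^\pm,e_2^\pm$ at $\pm$, and an edge $e_3^\pm$ from $\pm$ to $\mp$.

Write $o(e)$ and $t(e)$ for the origin and terminus of an edge. For a block $E$, the algebra $C^*(E)$ is universal for orthogonal projections $p_v$ and partial isometries $s_e$ with orthogonal ranges such that
$$s_e^*s_e=p_{t(e)},\qquad s_es_e^*\le p_{o(e)},\qquad p_v=\sum_{o(e)=v}s_es_e^*.$$
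The last relation is omitted for $R_\infty$.

We use the following standard facts [Cu, DT, Pa]. The algebra $C^*(E)$ is a unital UCT Kirchberg algebra. Its $K_0$-group is presented by the generators $[p_v]$ and the relations $[p_v]=\sum_{o(e)=v}[p_{t(e)}]$, with no relation for $R_\infty$. The K-groups are
$$(\mathbb Z/(k-1),0)\ \text{ for }R_k\ (k<\infty),\qquad(\mathbb Z,0)\ \text{ for }R_\infty,\qquad(\mathbb Z,\mathbb Z)\ \text{ for }Q.$$

Let $X_E$ be the Cantor space of infinite paths; for $R_\infty$, finite paths are included too. Then $C^*(E)=C_r^*(G_E)$, where
$$G_E=\{(\mu x,|\mu|-|\nu|,\nu x)\}.$$
Here $x\in X_E$, and $\mu,\nu$ are finite paths ending at the origin of $x$. The middle coordinate is a cocycle $c:G_E\to\mathbb Z$. Every element of $S(G_E)$ is a finite disjoint union of *basic* bisections
$$s_\mu\Big(1-\sum_{e\in I}s_es_e^*\Big)s_\nu^*,\qquad I\text{ finite}.$$

We need an explicit generator of $K_1(C^*(Q))$. Put
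$$\xi_1^\pm=s_{e_1^\pm}+s_{e_3^\pm},\qquad \xi_2^\pm=s_{e_2^\pm}+p_\mp,\qquad u_Q=\xi_1^+(\xi_1^-)^*+\xi_2^+(\xi_2^-)^*.$$
For each sign, $\xi_1^\pm$ and $\xi_2^\pm$ are isometries whose range projections sum to $1$. So $u_Q$ is a unitary in $S(G_Q)$.

The Toeplitz algebra of $Q$ is an extension of $C^*(Q)$ by $\mathcal K\oplus\mathcal K$. The defects $\delta_\pm=p_\pm-\sum_{o(e)=\pm}s_es_e^*$ are minimal projections in the two summands. In the Toeplitz algebra, the formula for $u_Q$ defines a partial isometry with source $1-\delta_-$ and range $1-\delta_+$. Hence the index of $u_Q$ is $\pm(1,-1)\in\mathbb Z^2$. This vector is primitive, so $[u_Q]$ generates $K_1(C^*(Q))\cong\mathbb Z$.

The next lemma is standard. Its proof follows Cuntz [Cu]; compare [Ma].

**Lemma 2.1.** *Let $F$ be a block and let $p,q\in P(G_F)$ be non-zero.*

1. *If $[p]=[q]$ in $K_0(C^*(F))$, then $g^*g=p$ and $gg^*=q$ for some $g\in S(G_F)$.*
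2. *Every element of $K_0(C^*(F))$ is the class of some $p'\in P(G_F)$ with $0\ne p'\lneq p$.*
3. *Every element of $K_1(C^*(F))$ equals $[u+1-p]$ for some $u\in S(G_F)$ with $u^*u=uu^*=p$.*

*Proof.* The set $p$ contains a cylinder $s_\mu s_\mu^*$. The path $\mu$ has arbitrarily many pairwise incomparable extensions ending at prescribed vertices. Hence $p$ contains the mutually orthogonal ranges of any finite number of isometries in $S(G_F)$.

Let $V$ be the set of non-zero elements of $P(G_F)$, modulo equivalence by elements of $S(G_F)$. By the previous paragraph, $V$ is a commutative semigroup under disjoint union, and every equation $x+z=y$ has a solution $z\in V$. So $V$ is a group.

The description of basic bisections shows that the vertex projections generate $V$. They satisfy the defining relations of $K_0$. Thus the natural map $V\to K_0(C^*(F))$ is an isomorphism, which gives (1). For (2), represent the given class $\kappa$ and the class $[p]-\kappa$ by disjoint non-empty sets, and apply (1) to their union and $p$.

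In (3), only $F=Q$ needs an argument. Take an isometry $w\in S(G_Q)$ with $ww^*\le p$, and put $u=wu_Q^mw^*+p-ww^*$ for the appropriate $m\in\mathbb Z$. ∎

The following lemma is the key step: towers can be introduced while prescribing the map on K-theory.

**Lemma 2.2.** *Let $E,F$ be blocks, let $0\ne p\in P(G_F)$, and let $N\ge2$. Let $\alpha:K_*(C^*(E))\to K_*(C^*(F))$ be a graded homomorphism. If $E=Q$, assume that $\alpha$ vanishes on $K_0$. If $E=R_k$ with $k<\infty$, assume that $\gcd(N,k-1)=1$.*

*Then there is an injective spatial homomorphism $\psi:C^*(E)\to C^*(F)$ with an $N$-tower, such that $\psi(1)\le p$ and $\psi_*=\alpha$.*

*Proof.* For each vertex $v$ of $E$ and each $j\in\mathbb Z/N$, define $\kappa_{v,j}\in K_0(C^*(F))$ as follows.

- For $R_\infty$, put $\kappa_{v,0}=\alpha[1]$, and $\kappa_{v,j}=0$ for $j\neq0$.
- For $R_k$ with $k<\infty$, put $\kappa_{v,j}=N'\alpha[1]$, where $NN'\equiv1\pmod{k-1}$.
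- For $Q$, put $\kappa_{v,j}=0$.

In all cases $\sum_j\kappa_{v,j}=\alpha[p_v]$. When $E$ is finite, we also have
$$\kappa_{v,j+1}=\sum_{o(e)=v}\kappa_{t(e),j}.\tag{2.1}$$

By Lemma 2.1(2), choose orthogonal non-zero projections $q_{v,j}\le p$ in $P(G_F)$ with $[q_{v,j}]=\kappa_{v,j}$. Next choose orthogonal non-zero $r_{e,j}\in P(G_F)$ with
$$r_{e,j}\le q_{o(e),j+1},\qquad[r_{e,j}]=\kappa_{t(e),j}.$$
We choose these one at a time, leaving a non-zero remainder at each step, with one exception. When $E$ is finite, the last edge out of $v$ receives the whole remainder of $q_{v,j+1}$. This has the required class by (2.1).

By Lemma 2.1(1), there is $g_{e,j}\in S(G_F)$ with source $q_{t(e),j}$ and range $r_{e,j}$. The elements
$$\psi(p_v)=\sum_jq_{v,j},\qquad\psi(s_e)=\sum_jg_{e,j}$$
satisfy the relations of $C^*(E)$. The resulting homomorphism is injective by simplicity and induces $\alpha$ on $K_0$. It maps basic bisections to bisections, so it is spatial. The projections $q_j=\sum_vq_{v,j}$ satisfy $\psi(s_e)q_j=q_{j+1}\psi(s_e)$, so they form an $N$-tower.

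It remains to correct the map on $K_1$ when $E=Q$. Put $r=r_{e_1^+,0}$. Replace $g_{e_1^+,0}$ by $ug_{e_1^+,0}$, where $u\in S(G_F)$ and $u^*u=uu^*=r$. This preserves all the properties above and multiplies $\psi(u_Q)$ on the left by $u+1-r$. By Lemma 2.1(3), we can therefore arrange that $\psi_*[u_Q]=\alpha[u_Q]$. ∎

### Two lemmas on paths

Call an edge of a block $E$ *$L$-small* if $E$ is finite, or if $E=R_\infty$ and the number of the edge is at most $L$. Let $G_E[L]$ be the union of the bisections $s_\mu s_\nu^*$ for which $\mu,\nu$ have length at most $L$ and consist of $L$-small edges. These sets are compact and open, and they increase to $G_E$.

The next lemma is a version of an observation about Deaconu–Renault groupoids in [ES2, §1].

**Lemma 2.3.** *Let $\gamma_1,\dots,\gamma_m\in G_E[L]$, with $\gamma_m\cdots\gamma_1$ defined. If $|c(\gamma_k\cdots\gamma_1)|\le M$ for all $k\le m$, then $\gamma_m\cdots\gamma_1\in G_E[L+2M]$.*

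*Proof.* We show by induction that $\gamma_k\cdots\gamma_1=(\mu x,|\mu|-|\nu|,\nu x)$, where $\mu,\nu$ consist of $L$-small edges and $|\nu|\le L+M$. This suffices, because then $|\mu|\le L+2M$.

The case $k=1$ is clear. For the inductive step, write $\gamma_{k+1}=(\mu'x',|\mu'|-|\nu'|,\nu'x')$ as in the definition of $G_E[L]$. Then $\nu'x'=\mu x$. If $\mu=\nu'\tau$, the new product is represented by the pair $(\mu'\tau,\nu)$. Otherwise $\nu'=\mu\tau$, and the new product is represented by $(\mu',\nu\tau)$. In that case
$$|\nu\tau|=|\nu'|-(|\mu|-|\nu|)\le L+M.\qquad∎$$

**Lemma 2.4.** *For each $g\in S(G_E)$ there is a finite set $\Lambda(g)\subseteq\mathbb Q$ with the following property. If $g^kx$ is defined for all $k\in\mathbb Z$ and the sequence $(c(g,g^kx))_{k\in\mathbb Z}$ is periodic, then its mean lies in $\Lambda(g)$.*

*Proof.* Replacing $g$ by $g^*$ changes the sign of the mean. So it suffices to show that only finitely many positive means occur.

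Decompose $g$ into basic bisections with data $(\mu,I,\nu)$. Choose $L$ larger than every $|\nu|$, and such that all edges in these data are $L$-small. Define the *window* of a path to be its longest initial segment that has length at most $L$ and consists of $L$-small edges. There are finitely many windows. The window of a path determines which basic bisection applies to it, and the corresponding $\nu$ is an initial segment of the window.

Suppose that $x$ gives a positive mean, and put $\sigma_k=c(g^k,x)$. Then $\sigma_k\to\infty$, so $(\sigma_k)_{k\ge0}$ attains its minimum. After moving $x$ along its orbit, we may assume that $\sigma_k\ge0$ for all $k\ge0$. We claim that, for such points, the window determines the sequence $(\sigma_k)_{k\ge0}$, and hence the mean.

Let $x=\tau z$ and $x'=\tau z'$ be two such points with window $\tau$. Suppose inductively that
$$g^kx=\tau_kz,\qquad g^kx'=\tau_kz',\qquad|\tau_k|=|\tau|+\sigma_k.$$
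If $|\tau|=L$, then $|\tau_k|\ge L$. If $|\tau|<L$, then neither $z$ nor $z'$ begins with an $L$-small edge. In both cases $g^kx$ and $g^kx'$ have the same window, and it is an initial segment of $\tau_k$. So the same basic bisection applies to both paths, and it replaces an initial segment of $\tau_k$. The cocycle increments therefore agree, and the induction continues. ∎

## 3. The inductive system

In Sections 3–6, fix $A$ and $d$ satisfying condition (a) of Theorem A. Put $d_n=d$ if $d<\infty$, and $d_n=n+1$ if $d=\infty$.

### The algebras

For $i=0,1$, write $K_i(A)$ as an increasing union of finitely generated subgroups $\Gamma_n^i$, $n\ge1$. Decompose each $\Gamma_n^i$ as a direct sum of non-zero cyclic groups. For such a cyclic group $C$, put $R_C=R_{|C|+1}$ and identify $K_0(C^*(R_C))$ with $C$.

Let $G_n$ be the disjoint union of the following groupoids $G_{E_1}\times\dots\times G_{E_{d_n}}$.

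| Type | Number of components | $(E_1,\dots,E_{d_n})$ | $(K_0,K_1)$ |
|---|---|---|---|
| even | one for each summand $C$ of $\Gamma_n^0$ | $(R_C,R_\infty,\dots,R_\infty)$ | $(C,0)$ |
| odd | one for each summand $C$ of $\Gamma_n^1$ | $(Q,R_C,R_\infty,\dots,R_\infty)$ | $(C,C)$ |
| null | one | $(R_2,\dots,R_2)$ | $(0,0)$ |

If $d=1$, every summand of $\Gamma_n^1$ is $\mathbb Z$, and the odd components are just $G_Q$.

In each component, at most one factor has torsion in its K-theory. So the Künneth theorem [Sc] naturally identifies the K-theory of the component with the graded tensor product of the K-groups of its factors. This gives the last column.

Put $B_n=C_r^*(G_n)$ and $X_n=G_n^{(0)}$. Let $c_n:G_n\to\mathbb Z^{d_n}$ be the product cocycle. Let $G_n[L]$ be the union, over the components, of the sets $\prod_lG_{E_l}[L]$.

A *product bisection* is an elementary tensor of bisections in a single component. Every element of $S(G_n)$ is a finite disjoint union of product bisections.

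### The connecting maps

Let $N=N_n$ be a prime larger than the orders of all finite cyclic summands of $\Gamma_n^0$ and $\Gamma^1_n$. Further lower bounds on $N_n$ are imposed below.

We need one explicit map. Choose distinct words $\mu_j$, $j\in\mathbb Z/N$, in the letters $1,2$, all of the same length and all beginning with $1$. Put $w_j=s_{\mu_j}\in\mathcal O_2$. Then $\theta(s_e)=\sum_jw_{j+1}s_ew_j^*$ defines a spatial endomorphism of $\mathcal O_2$, and
$$\theta(g)=\sum_jw_{j+k}\,g\,w_j^*\qquad\text{if }c\equiv k\text{ on }g.\tag{3.1}$$
It has the $N$-tower $(w_jw_j^*)_j$, and $\theta(1)\le s_1s_1^*$.

From every summand of $B_n$ to every summand of $B_{n+1}$ we define a *partial map*
$$\psi_1\otimes\dots\otimes\psi_{d_n},$$
followed by $x\mapsto x\otimes1$ if $d=\infty$. From the null summand to the null summand, every $\psi_l$ is $\theta$. In all other cases the $\psi_l$ come from Lemma 2.2, with the following maps on K-theory.

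- **Even to even.** The map $\psi_1$ induces the relevant matrix entry $C\to C'$ of the inclusion $\Gamma_n^0\to\Gamma_{n+1}^0$. The other factors induce the identity.
- **Odd to odd, $d\ge2$.** The map $\psi_1$ induces zero on $K_0$ and the identity on $K_1$. The map $\psi_2$ induces the matrix entry of $\Gamma_n^1\to\Gamma_{n+1}^1$. The other factors induce the identity.
- **Odd to odd, $d=1$.** The map $\psi_1$ induces zero on $K_0$ and the matrix entry on $K_1$.
- **All remaining cases.** Every $\psi_l$ induces zero.

Lemma 2.2 lets us place $\psi_1(1)$ under any non-empty compact open set. We use this to make the ranges of the partial maps mutually orthogonal, with the images of the units not summing to $1$.

Let $\phi_n:B_n\to B_{n+1}$ be the sum of the partial maps. It is injective, non-unital and spatial. Tensoring the towers of the factors and summing over the partial maps gives an $N_n$-tower for $\phi_n$ with respect to $c_n$.

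**Lemma 3.1.** *The limit $B=\varinjlim(B_n,\phi_n)$ is a stable UCT Kirchberg algebra with $K_*(B)\cong K_*(A)$. Every element of $K_0(B)$ is represented by a non-zero projection in some $P(G_n)$.*

*Proof.* The summands are simple and all partial maps are injective. So every non-zero element of $B_n$ is full in $B_{n+1}$, and $B$ is simple. Separability, nuclearity, the UCT and pure infiniteness pass to the limit; see [KR] for the last property. The units of the $B_n$ form a strictly increasing approximate unit of projections. Hence $B$ is non-unital, and so stable.

By naturality of the Künneth isomorphism, $\phi_n$ induces the inclusion on $K_1(B_n)=\Gamma_n^1$. On $K_0(B_n)=\Gamma_n^0\oplus\Gamma_n^1$, it induces the inclusion on the first summand and zero on the second. So $K_*(B)\cong K_*(A)$.

By Lemma 2.1(2), each element of $\Gamma_n^0$ is represented by a sum of projections $p'\otimes1\otimes\dots\otimes1$ in the even components. Adding the unit of the null component ensures that the sum is non-zero. ∎

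### The choice of the primes

Fix an enumeration of each $S(G_m)$. Suppose that $\phi_1,\dots,\phi_{n-1}$ have been chosen. Let $\mathcal F_n\subseteq S(G_n)$ consist of the images of the first $n$ elements of each $S(G_m)$, $m\le n$, together with their adjoints. Choose $L_n\ge1$ such that every member of $\mathcal F_n$ is contained in $G_n[L_n]$.

Call $g\in S(G_n)$ *split* if it is a finite sum $\sum_\rho g_\rho$ of product bisections, where $g_\rho=e_\rho g_\rho e_\rho$ for mutually orthogonal $e_\rho\in P(G_n)$. Product bisections are split. The map $\phi_n$ sends split elements to split elements, because its partial maps are tensor products with orthogonal ranges.

An orbit of a split element stays in one $e_\rho$, where the element acts coordinatewise. So Lemma 2.4 gives a finite set $\Lambda_n\subseteq\mathbb Q$ with the following property: if $g\in\mathcal F_n$ is split and $(c_n(g,g^kx))_{k\in\mathbb Z}$ is defined and periodic, then every coordinate of its mean lies in $\Lambda_n$.

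In addition to the earlier bound, we require:

- **(N1)** $N_n>N_{n-1}$ if $n>1$;
- **(N2)** $N_n>(d_n+1)L_n$;
- **(N3)** $N_n>|u|$ for every fraction $u/v\in\Lambda_n$ in lowest terms.

All the requirements on the prime $N_n$ are lower bounds that depend only on earlier choices. So the system can be constructed recursively.

## 4. The limit groupoid

Regard each $B_n$ as a subalgebra of $B$. Put
$$S=\bigcup_nS(G_n),\qquad P=\bigcup_nP(G_n),\qquad C^*(P)=C_0(X).$$
The finite sets $\mathcal F_n$ increase to $S$. The space $X$ is totally disconnected, and its compact open subsets are exactly the elements of $P$. It has no isolated points, since no $X_n$ has any.

The inverse semigroup $S$ normalises $C_0(X)$, so it acts on $X$ by partial homeomorphisms. Let $Y_n\subseteq X$ be the compact open set $1_{B_n}$. The inclusion $C(X_n)\subseteq C(Y_n)$ gives an $S(G_n)$-equivariant surjection $\pi_n:Y_n\to X_n$. We abbreviate $c_n(g,\pi_ny)$ to $c_n(g,y)$.

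The tower for $\phi_n$ partitions $Y_n$. It therefore defines a locally constant function $h_n:Y_n\to(\mathbb Z/N_n)^{d_n}$ such that
$$h_n(gy)=h_n(y)+c_n(g,y)\pmod{N_n}\qquad(g\in S(G_n),\ y\in g^*g).\tag{4.1}$$

Let $G$ be the groupoid of germs of the action of $S$ on $X$ [Ex, §4]. Its arrows are the classes $[g,y]$ with $y\in g^*g$, where $[g,y]=[g',y]$ if $gp=g'p$ for some $p\in P$ containing $y$. The compact open bisections $\Theta(g)=\{[g,y]:y\in g^*g\}$ form a countable basis for an étale topology on $G$.

**Proposition 4.1.** *The groupoid $G$ is principal and Hausdorff. There is an isomorphism $B\to C_r^*(G)$ sending $g$ to $\Theta(g)$, and it maps $S$ onto $S(G)$.*

*Proof.* Suppose that $gy=y$, and choose $n$ with $g\in\mathcal F_n$. By (4.1), $c_n(g,y)\equiv0\pmod{N_n}$. Since $\|c_n(g,y)\|_\infty\le L_n<N_n$, we get $c_n(g,y)=0$.

The arrow of $g$ at $\pi_ny$ thus has equal source and range, and degree zero. It is therefore a unit of $G_n$. So $p=g\cap X_n\in P(G_n)$ contains $\pi_ny$ and satisfies $gp=p$. Hence $[g,y]$ is a unit, and $G$ is principal. The continuous map $(\mathsf r,\mathsf s):G\to X\times X$ is then injective, so $G$ is Hausdorff.

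The map $\Theta:S\to C_r^*(G)$ preserves products, adjoints and disjoint unions. A compact open bisection of $G$ is a finite disjoint union of sets $\Theta(g_i)$. These $g_i$ have orthogonal sources and orthogonal ranges, so $\sum_ig_i\in S$. Thus $\Theta(S)=S(G)$.

The map $\Theta$ preserves the graph relations in each tensor factor of $B_n$. It also preserves the commutation of different factors and the orthogonality of different summands. By universality and nuclearity of the graph algebras, there is a homomorphism $B_n\to C_r^*(G)$ agreeing with $\Theta$ on the generators. By the description of basic bisections, it agrees with $\Theta$ on all of $S(G_n)$.

These homomorphisms are compatible and give a surjection $B\to C_r^*(G)$. It is injective because $B$ is simple. ∎

From now on we identify $B$ with $C_r^*(G)$ and $S$ with $S(G)$. For $p\in P$, the restriction $G|_p$ is a model for $pBp$.

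**Lemma 4.2.** *For $p,q\in P$ with $p\ne0$, there is $w\in S$ with $w^*w=q$ and $ww^*\le p$.*

*Proof.* For large $n$, both projections lie in $P(G_n)$, and $p$ meets every component of $X_n$. In each component, $p$ contains a product of cylinders. Hence it contains the range of a product bisection that is an isometry of that summand. Sum these isometries and multiply on the right by $q$. ∎

**Lemma 4.3.** *For all $n$ and $M$, there is a compact subset of $G$ containing every arrow $[g_m\cdots g_1,y]$ such that $g_1,\dots,g_m\in\mathcal F_n$ and $\|c_n(g_k\cdots g_1,y)\|_\infty\le M$ for all $k\le m$.*

*Proof.* Cover $G_n[L_n+2M]$ by finitely many $a_1,\dots,a_r\in S(G_n)$. By Lemma 2.3, applied in each coordinate, the arrow of $g_m\cdots g_1$ at $\pi_ny$ lies in some $a_i$. These two bisections then agree over a compact open neighbourhood of $\pi_ny$. So $[g_m\cdots g_1,y]\in\Theta(a_i)$. ∎

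## 5. The dimension

**Proposition 5.1.** *For every non-zero $p\in P$, we have $\operatorname{dad}(G|_p)=\operatorname{dad}(G)=d$.*

*Proof.* Intersecting covers with $p$ shows that $\operatorname{dad}(G|_p)\le\operatorname{dad}(G)$.

*Upper bound.* Assume $d<\infty$, and let $K\subseteq G$ be open and relatively compact. Choose $n$ such that the members of $\mathcal F_n$ cover $K$. Write $L=L_n$ and $N=N_n$. By (N2), the intervals
$$J_i=\{iL,\dots,iL+L-1\},\qquad0\le i\le d,$$
are pairwise disjoint modulo $N$. Put
$$U_i=\{y\in Y_n:\text{no coordinate of }h_n(y)\text{ lies in }J_i\}.$$
There are $d$ coordinates and $d+1$ intervals. So these clopen sets cover $Y_n$, which contains $\mathsf s(K)\cup\mathsf r(K)$.

Consider the subgroupoid generated by the arrows of $K$ with both ends in $U_i$. Each of its elements has the form $[g_m\cdots g_1,y]$, where $g_k\in\mathcal F_n$ and where $y$ and all the points $g_k\cdots g_1y$ lie in $U_i$.

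Lift $h_n(y)$ to $\tilde h\in\mathbb Z^d$. By (4.1), every coordinate of $\tilde h+c_n(g_k\cdots g_1,y)$ avoids $J_i+N\mathbb Z$. Each coordinate changes by at most $L$ at each step, so it cannot jump over $L$ consecutive integers. Hence $\|c_n(g_k\cdots g_1,y)\|_\infty\le N$ for all $k$. By Lemma 4.3, the subgroupoid is relatively compact. So $\operatorname{dad}(G)\le d$.

*Lower bound.* It suffices to show that $\operatorname{dad}(G|_p)\ge m$ whenever $m=d_n$ for some $n$. In the null summand of $B_n$, let $T_l$ be the isometry with $s_1$ in the $l$-th factor and $1$ in the others. Put $f=(s_2s_2^*)^{\otimes m}$. For $k\in\mathbb Z_{\ge0}^m$, write $T^k=T_1^{k_1}\cdots T_m^{k_m}$. The projections $T^kf(T^k)^*$ are non-zero and pairwise orthogonal.

By Lemma 4.2, we may conjugate all these elements into $S(G|_p)$. Pick $y\in f$. Then the points $y_k=T^ky$ are distinct. Let $K$ be the union of the bisections $T^a(T^b)^*$ with $a,b\in\{0,1\}^m$. It contains an arrow from $y_k$ to $y_{k'}$ whenever $\|k-k'\|_\infty\le1$.

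Suppose that $\operatorname{dad}(G|_p)\le m-1$, and take a cover $U_0,\dots,U_{m-1}$ for $K$. The corresponding $m$ subgroupoids are relatively compact. So together they are covered by some finite number $M$ of bisections.

Colour each $k\in\{0,\dots,M\}^m$ by an index $i$ with $y_k\in U_i$. The Hex theorem [Ga] says that every $m$-colouring of this cube has a monochromatic path, with steps of $\ell^\infty$-length one, joining two opposite faces. Such a path visits at least $M+1$ points. So one of the subgroupoids contains $M+1$ arrows with a common source. These cannot be covered by $M$ bisections, a contradiction. ∎

## 6. Recovering the primes

An *odometer* is a dynamical system conjugate to addition of $1$ on $\varprojlim\mathbb Z/b_k$, where $b_k\mid b_{k+1}$ and $b_k\to\infty$. It has no finite orbits, and each locally constant function on it factors through some $\mathbb Z/b_k$.

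Its *prime set* is the set of primes dividing some $b_k$. This is a conjugacy invariant, since it consists of the primes $\ell$ for which the system factors onto a cycle of length $\ell$.

An *odometer in* an ample groupoid $H$ is a pair $(g,Z)$, where $g\in S(H)$, the set $Z\subseteq g^*g$ is compact, $gZ=Z$, and $g$ acts on $Z$ as an odometer.

**Proposition 6.1.** *Let $\mathcal N=\{N_1,N_2,\dots\}$.*

1. *The prime set of every odometer in $G$ contains all but finitely many elements of $\mathcal N$.*
2. *For every non-zero $p\in P$, there is an odometer in $G|_p$ with prime set exactly $\mathcal N$.*

*Proof.* (1) Let $(g,Z)$ be an odometer, with $g\in S(G_n)$.

We first reduce to the case where $g$ is a product bisection. Decompose $g$ into product bisections. Their sources partition $Z$, and for some $k$ the fibres of $Z\to\mathbb Z/b_k$ refine this partition. On one such fibre $Z'$, the map $g^{b_k}$ is given by a fixed composition $g'$ of the pieces. This composition is again a product bisection. Moreover, $(g',Z')$ is an odometer whose prime set is contained in that of $(g,Z)$. So we may replace $(g,Z)$ by $(g',Z')$.

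For all sufficiently large $m$, the element $g$ now lies in $\mathcal F_m$ and is split in $S(G_m)$. Fix such an $m$ and a point $z\in Z$. The functions $c_m(g,\cdot)$ and $h_m$ are locally constant on $Z$. So they are invariant under $g^b$, for some $b\ge1$ all of whose prime factors lie in the prime set of $(g,Z)$. The sequence $(c_m(g,g^kz))_{k\in\mathbb Z}$ is therefore periodic, with mean
$$\lambda=c_m(g^b,z)/b.$$

Suppose that $\lambda=0$. Then the values $c_m(g^k,z)$, $k\ge1$, are bounded. By Lemma 4.3, the arrows $[g^k,z]$ lie in a compact set. They have a common source, so there are only finitely many of them. Then $z$ has a finite orbit, which is impossible.

So some coordinate of $\lambda$ is a non-zero fraction $u/v\in\Lambda_m$, written in lowest terms. Since $h_m(g^bz)=h_m(z)$, equation (4.1) gives $b\lambda\equiv0\pmod{N_m}$. Hence $N_m\mid bu$. By (N3), $0<|u|<N_m$. As $N_m$ is prime, it divides $b$. This proves (1).

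(2) Let $g=s_1\otimes1\otimes\dots\otimes1$ in the null summand of $B_1$. We construct periodic $g$-orbits $Z_n$ in the null component of $X_n$ such that
$$|Z_n|=N_1\cdots N_{n-1},\qquad c_n(g,x)=(1,0,\dots,0)\quad(x\in Z_n).$$
Start with $Z_1=\{(1^\infty,\dots,1^\infty)\}$.

Given $Z_n$, let $\mu_j$ be the words used to define $\theta$ at stage $n$. For $x=(x_1,\dots,x_{d_n})\in Z_n$ and $j\in\mathbb Z/N_n$, define a point of the null component of $X_{n+1}$ by
$$\iota(x,j)=(\mu_jx_1,\mu_0x_2,\dots,\mu_0x_{d_n}).$$
If $d=\infty$, append the coordinate $1^\infty$. By (3.1), the map of unit spaces dual to $\phi_n$ sends $\iota(x,j)$ to $x$, and
$$g\,\iota(x,j)=\iota(gx,j+1).$$
The cocycle value is again $(1,0,\dots,0)$, because the words $\mu_j$ have equal length. By (N1), $N_n$ is coprime to $|Z_n|$. So the points $\iota(x,j)$ form a single orbit $Z_{n+1}$, of size $N_n|Z_n|$.

The space $Y_1$ is the inverse limit of the supports of $1_{B_1}$ in the spaces $X_n$. It therefore contains $Z=\varprojlim Z_n$, and $(g,Z)$ is an odometer with prime set $\mathcal N$. Finally, apply Lemma 4.2 with $q=1_{B_1}$, and take $(wgw^*,wZ)$. ∎

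### Proof of (a)⇒(c) in Theorem A

We run the construction along a binary tree. Suppose that $\phi_1,\dots,\phi_{n-1}$ have been defined for each of the $2^{n-1}$ binary words of length $n-1$. Choose distinct primes $N_n^0$ and $N_n^1$ that exceed all previously chosen primes and satisfy the lower bounds for all these finitely many systems. Extend each system once with each prime.

For every $\omega\in\{0,1\}^{\mathbb N}$, this gives a principal ample groupoid $G^\omega$ built from the primes $\mathcal N_\omega=\{N_n^{\omega_n}:n\ge1\}$.

If $A$ is non-unital, then $G^\omega$ is a model for $A$, by Lemma 3.1, Proposition 4.1 and the Kirchberg–Phillips theorem. If $A$ is unital, use Lemma 3.1 to choose a non-empty compact open set $p_\omega$ whose class corresponds to $[1_A]$. Then $G^\omega|_{p_\omega}$ is a model for $A$ with Cantor unit space. In both cases the dimension is $d$, by Proposition 5.1.

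Suppose that $G^\omega$ and $G^{\omega'}$ have isomorphic restrictions to non-empty compact open sets. By Proposition 6.1(2), $G^{\omega'}$ contains an odometer with prime set $\mathcal N_\omega$. By Proposition 6.1(1), $\mathcal N_{\omega'}\setminus\mathcal N_\omega$ is finite. So $\omega$ and $\omega'$ agree eventually.

The classes of eventual agreement are countable, so there are $2^{\aleph_0}$ of them. Choosing one sequence from each class proves (c). ∎

## 7. The obstruction, and diagonal dimension

The implication (c)⇒(b) is trivial. For (b)⇒(a) we use the following ample version of [GWY, Proposition 7.1].

**Lemma 7.1.** *Let $H$ be an ample groupoid with compact unit space and $\operatorname{dad}(H)\le d<\infty$. Let $K\subseteq H$ be compact and let $\varepsilon>0$. Then there are compact open subgroupoids $H_0,\dots,H_d$ containing $H^{(0)}$, and a continuous partition of unity $f_0,\dots,f_d$ on $H^{(0)}$, such that for all $\gamma\in K$ and all $i$:*

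- *$|f_i(\mathsf r\gamma)-f_i(\mathsf s\gamma)|<\varepsilon$;*
- *if $f_i(\mathsf r\gamma)\ne0$, then $\gamma\in H_i$.*

*Proof.* We may assume that $K$ is compact, open and symmetric, and contains $H^{(0)}$. Fix an integer $M>(d+2)/\varepsilon$. Apply the definition of dimension to $K^{2M+1}$, and shrink the cover to a clopen cover $U_0,\dots,U_d$. Let $H_i'$ be the corresponding relatively compact subgroupoids.

Put $U_i^k=\mathsf r(K^kU_i)$. Let $H_i$ be generated by $H^{(0)}$ and the arrows of $K$ with both ends in $U_i^M$. Joining each point of $U_i^M$ to $U_i$ by an arrow of $K^M$ shows that
$$H_i\subseteq H^{(0)}\cup K^MH_i'K^M.$$
So the source fibres of $H_i$ have uniformly bounded size. Every element of $H_i$ is therefore a product of boundedly many generators. Since the generating set is compact and open, so is $H_i$.

Put $f_i'=\frac1M\sum_{k=0}^{M-1}1_{U_i^k}$ and $f_i=f_i'/\sum_jf_j'$. We have $\sum_jf_j'\ge1$, and each $f_i'$ varies by at most $1/M$ along arrows of $K$. So $f_i$ varies by at most $(d+2)/M$. If $\gamma\in K$ and $f_i(\mathsf r\gamma)\ne0$, then both ends of $\gamma$ lie in $U_i^M$, so $\gamma\in H_i$. ∎

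We use two further standard facts.

First, a compact principal ample groupoid is a finite disjoint union of groupoids $\{1,\dots,k\}^2\times Y$, with $Y$ compact and totally disconnected [GPS, Lemma 3.4]. A twist over it is trivial: choose continuous sections over the sets $\{(i,1)\}\times Y$ and use them to form matrix units. Its twisted C\*-algebra is therefore a finite sum of algebras $M_k(C(Y))$, and so is AF.

Second, an element of a twisted groupoid C\*-algebra supported in a compact set $K$ has norm at most a constant, depending only on $K$, times its supremum norm. So the functions $f_i$ and $f_i^{1/2}$ almost commute with any given finite set of elements supported in $K$, once $\varepsilon$ is small.

### Proof of (b)⇒(a) in Theorem A

We must show that $d\ne0$, and that $K_1(A)$ is torsion-free if $d=1$. Restricting to a non-empty compact open set replaces $A$ by a full corner and does not increase the dimension. So we may assume that the unit space is compact.

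If the dimension is zero, Lemma 7.1 puts every compact set inside a compact open subgroupoid. Then $A$ is AF, which contradicts pure infiniteness.

Suppose that the dimension is one. Jaime and Willett [JW, Theorem 1.5] proved that a unital C\*-algebra of complexity rank at most one has torsion-free $K_1$. By [JW, Definition 1.1], the following condition implies complexity rank at most one. For every finite set $\mathcal X\subseteq A$ and every $\delta>0$, there are AF subalgebras $C$, $D$ and $E\subseteq C\cap D$ containing $1_A$, and a positive contraction $h\in E$, such that for all $x\in\mathcal X$:

- $\|[h,x]\|<\delta$;
- $hx$, $(1-h)x$ and $h(1-h)x$ are within $\delta$ of $C$, $D$ and $E$, respectively.

By density, we may assume that the elements of $\mathcal X$ are supported in a compact set $K$. Apply Lemma 7.1 with small $\varepsilon$. Take $h=f_0$, and let $C,D,E$ be the twisted algebras of $H_0$, $H_1$ and $H_0\cap H_1$. The three memberships hold exactly, and the commutators are small. Hence $K_1(A)$ is torsion-free. This completes the proof of Theorem A. ∎

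### Diagonal dimension

Recall from [LLW] that $\dim_{\rm diag}(D\subseteq A)\le d$ if the identity of $A$ is a point-norm limit of compositions of completely positive maps
$$A\xrightarrow{\ \psi\ }F_0\oplus\dots\oplus F_d\xrightarrow{\ \varphi\ }A$$
with the following properties. Each $F_i$ is finite-dimensional, with a chosen diagonal. The map $\psi$ is contractive and sends $D$ into the diagonal. Each $\varphi|_{F_i}$ is contractive and of order zero, and sends matrix units to normalisers of $D$.

The next equality was anticipated in [LLW, Remark 6.8] and in the final remark of [ES2]. Its proof is the standard argument from [GWY, §8].

**Proposition 7.2.** *If $H$ is a principal ample groupoid with compact unit space, then*
$$\dim_{\rm diag}\big(C(H^{(0)})\subseteq C_r^*(H)\big)=\operatorname{dad}(H).$$

*Proof.* The inequality $\ge$ is [LLW, Theorem 6.7]. For the converse, let $d=\operatorname{dad}(H)<\infty$. Let $\mathcal X$ be a finite set of elements supported in a compact set $K$, and apply Lemma 7.1 with small $\varepsilon$. For $x\in\mathcal X$, the elements $x_i=f_i^{1/2}xf_i^{1/2}$ lie in $C^*(H_i)$, and $\sum_ix_i$ is close to $x$.

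Write $C^*(H_i)$ as a finite sum of algebras $M_k(C(Y))$, and choose fine clopen partitions of the spaces $Y$. Let $F_i\subseteq C^*(H_i)$ consist of the functions that are constant on the cells. Evaluation at one point of each cell defines a unital homomorphism $\rho_i:C^*(H_i)\to F_i$. It maps $C(H^{(0)})$ into the diagonal, and $\rho_i(x_i)$ is close to $x_i$. By Arveson's theorem, extend $\rho_i$ to a unital completely positive map on $C_r^*(H)$. Then
$$\psi(a)=\big(\rho_i(f_i^{1/2}af_i^{1/2})\big)_{i=0}^d,\qquad\varphi(a_0,\dots,a_d)=\sum_ia_i$$
have the required properties. ∎

*Proof of Corollary B.* The groupoids in Theorem A(c) give C\*-diagonals with Cantor spectrum. They are pairwise non-conjugate by [Ku, Re], and they have diagonal dimension $d$ by Proposition 7.2. The last assertion follows because $K_1(\mathcal O_k)=0$ for $2\le k\le\infty$. ∎

## References

[BCSS] J. H. Brown, L. O. Clark, A. Sierakowski, A. Sims, *Purely infinite simple C\*-algebras that are principal groupoid C\*-algebras*, J. Math. Anal. Appl. 439 (2016).

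[BDGW] C. Bönicke, C. Dell'Aiera, J. Gabe, R. Willett, *Dynamic asymptotic dimension and Matui's HK conjecture*, Proc. Lond. Math. Soc. 126 (2023).

[Cu] J. Cuntz, *K-theory for certain C\*-algebras*, Ann. of Math. 113 (1981).

[DPS] R. J. Deeley, I. F. Putnam, K. R. Strung, *Orbit-breaking in Deaconu–Renault groupoids and models for UCT Kirchberg algebras*, arXiv:2609.31883.

[DT] D. Drinen, M. Tomforde, *Computing K-theory and Ext for graph C\*-algebras*, Illinois J. Math. 46 (2002).

[ES1] S. Evington, P. Sibbel, *C\*-diagonals with Cantor spectrum in Cuntz algebras*, arXiv:2506.22163.

[ES2] S. Evington, P. Sibbel, *Principal groupoid models for Cuntz algebras and their dynamic asymptotic dimension*, arXiv:2512.01812.

[ES3] S. Evington, P. Sibbel, *Principal groupoid models for stable UCT Kirchberg algebras*, arXiv:2605.30147.

[ES4] S. Evington, P. Sibbel, *Every classifiable simple C\*-algebra has a C\*-diagonal*, arXiv:2611.04648.

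[Ex] R. Exel, *Inverse semigroups and combinatorial C\*-algebras*, Bull. Braz. Math. Soc. 39 (2008).

[Ga] D. Gale, *The game of Hex and the Brouwer fixed-point theorem*, Amer. Math. Monthly 86 (1979).

[GPS] T. Giordano, I. Putnam, C. Skau, *Affable equivalence relations and orbit structure of Cantor dynamical systems*, Ergodic Theory Dynam. Systems 24 (2004).

[GWY] E. Guentner, R. Willett, G. Yu, *Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and C\*-algebras*, Math. Ann. 367 (2017).

[JW] A. Jaime, R. Willett, *Complexity rank for C\*-algebras*, arXiv:2205.04704.

[KR] E. Kirchberg, M. Rørdam, *Non-simple purely infinite C\*-algebras*, Amer. J. Math. 122 (2000).

[Ku] A. Kumjian, *On C\*-diagonals*, Canad. J. Math. 38 (1986).

[Li] X. Li, *Every classifiable simple C\*-algebra has a Cartan subalgebra*, Invent. Math. 219 (2020).

[LLW] K. Li, H.-C. Liao, W. Winter, *The diagonal dimension of sub-C\*-algebras*, arXiv:2303.16762.

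[Ma] H. Matui, *Topological full groups of one-sided shifts of finite type*, J. Reine Angew. Math. 705 (2015).

[OY] D. Oyetunbi, D. Yang, *A principal groupoid model for Kirchberg algebras*, arXiv:2612.15759.

[Pa] A. L. T. Paterson, *Graph inverse semigroups, groupoids and their C\*-algebras*, J. Operator Theory 48 (2002).

[Ph] N. C. Phillips, *A classification theorem for nuclear purely infinite simple C\*-algebras*, Doc. Math. 5 (2000).

[Re] J. Renault, *Cartan subalgebras in C\*-algebras*, Irish Math. Soc. Bull. 61 (2008).

[Rø] M. Rørdam, *Classification of nuclear, simple C\*-algebras*, Encyclopaedia Math. Sci. 126, Springer, 2002.

[Sc] C. Schochet, *Topological methods for C\*-algebras II: geometric resolutions and the Künneth formula*, Pacific J. Math. 98 (1982).

[SW] P. Sibbel, W. Winter, *A Cantor spectrum diagonal in $\mathcal O_2$*, arXiv:2409.03511.
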